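# The mean-field limit of three-dimensional Coulomb and gravitational particles with vanishing noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the three-dimensional Vlasov–Poisson equation from $N$ point particles interacting through the exact Coulomb or Newton force. There is no cutoff, the time interval is arbitrary, and the initial data are independent. Each velocity receives a Brownian perturbation whose diffusivity may be as small as $N^{-2/3+\delta}$. For fixed diffusivity, the same theorem gives a cutoff-free derivation of the gravitational Vlasov–Poisson–Fokker–Planck equation. In the repulsive case it also gives the total variation rate $N^{-1/3+\delta}$ on every time interval.

## 1. Introduction

Let $\Phi(x)=\iota/|x|$ and $K=-\nabla\Phi$ on $\mathbb R^3$, where $\iota=1$ (repulsive) or $\iota=-1$ (gravitational). For $\nu\in(0,1]$ and $\beta\in[0,1]$, consider particles $Z_i=(X_i,V_i)$ with

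$$dX_i=V_i\,dt,\qquad dV_i=\frac1N\sum_{j\ne i}K(X_i-X_j)\,dt-\beta V_i\,dt+\sqrt{2\nu}\,dB_i. \tag{1}$$

The $Z_i(0)$ are independent with density $f_0$, and are independent of the independent Brownian motions $B_i$. The solution exists up to the time $\zeta\le\infty$ at which the infimum of the mutual distances reaches zero. Let $F_{N,k}(t)$ be the law of $Z^{[k]}(t)=(Z_1,\dots,Z_k)(t)$ on the event $\{t<\zeta\}$.

The expected limit is

$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=\beta\,\mathrm{div}_v(vf)+\nu\Delta_vf,\qquad E=K*\rho,\quad \rho=\int f\,dv. \tag{2}$$

This is the Vlasov–Poisson–Fokker–Planck equation (VPFP). For $\nu=\beta=0$ it is the Vlasov–Poisson equation.

We consider solutions with bounded $\rho$, so that $E$ is bounded and log-Lipschitz. By a solution we mean that $f_t$ is the law of $\bar Z_i(t)$, where

$$d\bar X_i=\bar V_i\,dt,\qquad d\bar V_i=E(t,\bar X_i)\,dt-\beta\bar V_i\,dt+\sqrt{2\nu}\,dB_i,\qquad \bar Z_i(0)=Z_i(0). \tag{3}$$

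### Previous results

**With a cutoff.** Lazarovici and Pickl [12] derived Vlasov–Poisson with the force cut off at distance $N^{-1/3+\delta}$. Feistl-Held and Pickl [7] reached $N^{-5/12+\delta}$. See [5, 9] for cut-off systems with noise.

**With a weaker singularity.** Bresch, Duerinckx and Jabin [3] treated $K\in L^2_{\rm loc}$. Duerinckx and Jabin [6] reached the two-dimensional Coulomb force, with or without noise. Nam and Nguyen [14] studied (1) with $\beta=0$ and $\nu=N^{-\gamma}$, $1/2<\gamma<1$. In three dimensions they proved weak convergence, without a rate, for $|K|\lesssim|x|^{-1-\alpha}$ with $\alpha<1$. They list the Coulomb case $\alpha=1$ and quantitative estimates as open problems.

**With fixed noise and repulsion.** Building on Bresch, Jabin and Soler [4], Feng and Wang [8] derived the repulsive three-dimensional VPFP equation for short times. Jiang and Wu obtained the total variation rate $N^{-1/3+\delta}$ for short times [10]. On arbitrary intervals $[0,T]$ they obtained the rate $N^{-\gamma_T}$, with $\gamma_T=q^{-1}e^{-c_TT}$ and $q>3$ [11].

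### Results

**Theorem 1.** Fix $A,T\ge1$ and $\delta>0$. There is $C=C(A,T,\delta)$ such that the following holds for $N\ge C$, either sign $\iota$, all $\beta\in[0,1]$, and
$$N^{-2/3+\delta}\le\nu\le1 .$$
Let $f$ solve (2) on $[0,T]$ with

$$f_0(z)\le Ae^{-|z|^2/A},\qquad \sup_{t\le T}\|\rho_t\|_\infty\le A. \tag{4}$$

Put $\pi_N=N^{-1/2}$ if $\iota=1$, and $\pi_N=C/\log N$ if $\iota=-1$.

**(a)** There is an event $\Omega_N\subset\{\zeta>T\}$ with $\mathbb P(\Omega_N)\ge1-\pi_N$ such that, for every $i$,
$$\mathbb E\Big[\mathbf 1_{\Omega_N}\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|\Big]\le N^{-1/3+\delta/3}.$$

**(b)** For $k\le N$, $t\le T$ and Borel sets $\Gamma\subset\mathbb R^{6k}$,
$$\big|F_{N,k}(t)(\Gamma)-f_t^{\otimes k}(\Gamma)\big|\le\pi_N+C_k\,\nu^{-1/2}N^{-1/3+\delta/3},$$
where $C_k=C_k(A,T,\delta)$. The last term is at most $C_kN^{-\delta/6}$.

**Corollary 2.** For either sign, the following hold.

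1. Let $f_0\in C^1_c(\mathbb R^6)$ be a probability density, and let $f^0$ be the global classical solution of the Vlasov–Poisson equation with this datum. Suppose that $\nu_N,\beta_N\to0$ and $\nu_N\ge N^{-2/3+\delta}$. Then $F_{N,k}(t)\to(f^0_t)^{\otimes k}$ in total variation for all $k$ and all $t\ge0$.
2. For fixed $\nu,\beta$ and any $f_0$ with a Gaussian upper bound, Theorem 1 applies to the global VPFP solution on every interval $[0,T]$.

To our knowledge, part 1 is the first cutoff-free derivation of three-dimensional Vlasov–Poisson with polynomially small noise. It settles the Coulomb problem of [14] for $\gamma<2/3$. At the smallest permitted $\nu$, the noise moves a particle by little more than one interparticle spacing in unit time.

The gravitational case is new even for fixed noise and short times. In the repulsive case with fixed noise, (b) replaces the exponent $\gamma_T$ of [11] by any exponent below $1/3$. We need no smoothness of $f_0$ for this, but we assume faster spatial decay than [11].

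We do not treat $\nu\le N^{-2/3}$. In particular, the purely deterministic problem remains open.

### Method

Our argument has a parallel in the work of Bedrossian and Papathanasiou [1] on (2) in a random *external* field. A random force is a divergence-free transport in $v$. Once it is frozen, the equation is solved by stochastic characteristics, with Lebesgue-norm bounds that do not see the roughness of the field. They cut off the nonlinearity when one weak control norm becomes large, close estimates of all orders for the cut-off problem, and remove the cutoff with a stopping time.

We apply a stopping argument to the BBGKY hierarchy. The random field is now the fluctuation of the particles' own field at scales above $N^{-1/3}$, and the control norm is its supremum.

We borrow three ideas:

- the energy weights, and the use of dissipation to absorb a velocity derivative, from [4];
- a near/far splitting with a clipped far field, and the conditioning of the initial data, which appear in [10, 11] with an $N$-independent splitting radius;
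- an anisotropic Gronwall estimate from [12].

There are two new ingredients. First, we run the hierarchy under an *exponential tilt* in the variables that are integrated out. Its zeroth level then becomes a concentration inequality, which shows that the fluctuating field is smaller than $\sqrt\nu$. Second, we replace positivity of the potential energy by a stopping rule, which we remove by analysing near-Keplerian encounters.

## 2. Set-up

We may assume that $a:=\delta/12\le1/100$ and that $N$ is large. Put

$$L=\log N,\quad \eta=N^{-1/3+a},\quad \lambda=N^{1/3-2a},\quad \varepsilon=N^{-1/3+3a},\quad h=\frac{aL}4,\quad p=\frac L{L-1}.$$

Then

$$N\eta^3=N^{3a},\quad \lambda\eta=N^{-a},\quad \lambda\varepsilon=N^a,\quad \frac{\lambda^2}{N\eta}=N^{-5a},\quad \frac{\varepsilon}{\sqrt\nu}\le N^{-3a},\quad e^{2h}=N^{a/2}. \tag{5}$$

Constants, including those implicit in $\lesssim$, depend only on $A,T,\delta$. They do not depend on $k$ unless this is indicated. We write $u\lessapprox w$ for $u\le e^{C\sqrt L}w$. This factor absorbs fixed powers of $L$ and is $N^{o(1)}$. An event is *negligible* if its probability is $O(N^{-10})$.

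The inequality $\|g\|_p\le\|g\|_1^{1-1/L}\|g\|_\infty^{1/L}$ gives

$$\|g\|_1\le m,\quad\|g\|_\infty\le N^nm\quad\Longrightarrow\quad\|g\|_p\le e^nm. \tag{6}$$

### Splitting the force

Let $\chi$ be a smooth radial probability density supported in the unit ball. Set $\Phi_r=\Phi*(r^{-3}\chi(\cdot/r))$ and $K_r=-\nabla\Phi_r$. By Newton's theorem,
$$\iota\Phi_r(x)=\int\frac{\chi(y)\,dy}{\max(|x|,r|y|)}.$$
Thus $K_r=K$ for $|x|\ge r$. Also $|\nabla^nK_r(x)|\lesssim(r+|x|)^{-2-n}$ for $n=0,1$, whence

$$|K_r(x)-K_r(y)|\lesssim|x-y|\big((r+|x|)^{-3}+(r+|y|)^{-3}\big). \tag{7}$$

Let $r_0=N^{-2}$. **From now on $Z_i$ denotes the global solution of (1) with $K$ replaced by $K_{r_0}$.** It coincides with the true solution as long as all distances exceed $r_0$.

Put $\Psi=\Phi_{r_0}-\Phi_\eta$ and $S=-\nabla\Psi$. The function $\Psi$ is radial and supported in $|x|\le\eta$. Moreover,

$$0\le\iota\Psi(x)\le\frac1{|x|},\qquad |S(x)|\lesssim(r_0+|x|)^{-2},\qquad |\Psi(x)|\ge\frac1{2r}\ \text{ if }|x|\le r,\ r_0\le r\le\tfrac1N. \tag{8}$$

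By (4), the field $E_\eta=K_\eta*\rho$ satisfies
$$\|E_\eta\|_\infty\lesssim1,\qquad\|\nabla E_\eta\|_\infty\lesssim L,\qquad\|E-E_\eta\|_\infty\lesssim\eta.$$
Define the fluctuating field and its size by
$$D(t,x)=\frac1N\sum_jK_\eta(x-X_j(t))-E_\eta(t,x),\qquad \bar D(t)=\sup_{|x|\le L}|D(t,x)|.$$
With $X_{ij}=X_i-X_j$ and $S_{ij}=S(X_{ij})$, the force on particle $i$ is
$$E_\eta(t,X_i)+D(t,X_i)+\frac1N\sum_jS_{ij}.$$

### The stopping time

Let $\Psi_-=\max(-\Psi,0)$ and
$$\Pi(t)=\max_i\frac1N\sum_{j\ne i}\Psi_-(X_{ij}(t)).$$
In the repulsive case $\Pi\equiv0$.

Set $\tau=0$ if $\max_iN^{-1}\sum_{j\ne i}|\Psi(X_{ij}(0))|>1$. Otherwise, let $\tau$ be the first time $t\ge0$ at which one of the following holds:

- **(τ1)** $\max_i|Z_i(t)|\ge L$, or $\min_{i\ne j}|X_{ij}(t)|\le N^{-3/2}$;
- **(τ2)** $\bar D(t)\ge\varepsilon$;
- **(τ3)** $\Pi(t)\ge h$, or $\int_0^t\Pi\,ds\ge1$.

We put $\tau=\infty$ if none of these occurs in $[0,T]$. The time $\tau$ is symmetric in the particle labels.

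### Linear estimates

Let $\omega(z)=\langle z\rangle^{-8}$, where $\langle z\rangle=(1+|z|^2)^{1/2}$.

**Lemma 3.** Let $Z_{s,t}(z)=(X_{s,t},V_{s,t})(z)$ be the flow of (3), with $E$ replaced by a bounded field $b$ that is smooth in $x$ with bounded derivatives.

1. For $g\ge0$, we have $\int\omega(z)\,\mathbb Eg(Z_{s,t}(z))\,dz\le C\int\omega g$. Here $C$ depends only on $T$ and $\int_s^t\|b\|_\infty$.
2. Let $b=E_\eta$. Then, for some constant $C_1$,
$$|\nabla_vX_{s,t}|\lesssim J(t-s),\qquad J(r):=L^{-1/2}e^{C_1\sqrt L\,r}.$$
Adding a force $u(t)$ changes a trajectory on $[0,T]$ by $\lessapprox\int_0^T|u|\,dt$.

*Proof.* For each Brownian path, the flow is a diffeomorphism with Jacobian $e^{-3\beta(t-s)}$. It satisfies $\langle Z_{s,t}(z)\rangle\le C(1+\sup_{[0,T]}|B|)\langle z\rangle$. Changing variables and taking expectations gives 1.

For 2, let $(y_x,y_v)$ be a derivative of the flow, or the difference of the two trajectories. Then $m=\sqrt L|y_x|+|y_v|$ satisfies $m'\le C_1\sqrt L\,m+|u|$, with $u=0$ in the first case. ∎

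Let $\bar Z_i^\eta$ solve (3) with the field $E_\eta$. By Lemma 3, its density is $\lesssim\omega$, and

$$\sup_{t\le T}|\bar Z_i-\bar Z_i^\eta|\lessapprox\eta. \tag{9}$$

Repeating this with $r\to0$ in place of $\eta$, and $\log(1/r)$ in place of $L$, shows that $f_t\lesssim\omega$.

For $t_*\le T$, $|y|\le L$ and a unit vector $\mathbf e$, define

$$\varphi_s(z)=\mathbb E\big[\mathbf e\cdot K_\eta(y-X_{s,t_*}(z))\big],\qquad 0\le s\le t_*, \tag{10}$$

using the flow of $E_\eta$. It solves $(\partial_s+\mathcal L)\varphi=0$, where
$$\mathcal L=v\cdot\nabla_x+(E_\eta-\beta v)\cdot\nabla_v+\nu\Delta_v.$$

**Lemma 4.** Put $g_s=|\nabla_v\varphi_s|/J(t_*-s)$. Then
$$\|\varphi_s\|_\infty\lesssim\eta^{-2},\qquad\|g_s\|_\infty\lesssim\eta^{-3},\qquad\int\omega g_s\lesssim L,$$
$$\int\omega\varphi_0^2+\nu\int_0^{t_*}\!\!\int\omega|\nabla_v\varphi_s|^2\,dz\,ds\lesssim\eta^{-1}.$$

*Proof.* The first bound is clear. By Lemma 3(2), $g_s(z)\lesssim\mathbb E(\eta+|y-X_{s,t_*}(z)|)^{-3}$. This gives the second bound and, with Lemma 3(1), the third.

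For the last bound, integrate $(\partial_s+\mathcal L)\varphi^2=2\nu|\nabla_v\varphi|^2$ against $\omega$. Then use $\mathcal L^*\omega\le C\omega$ and $\int\omega\varphi_{t_*}^2\lesssim\|K_\eta\|_2^2\lesssim\eta^{-1}$. ∎

Let $\mathbf 1_L$ be the indicator of $\{|z|\le L\}\subset\mathbb R^6$. From (6), (8), Lemma 4 and $\mathbf 1_L\lesssim L^8\omega$ we obtain

$$\sup_x\|S(x-\cdot)\mathbf 1_L\|_p\lessapprox\eta,\qquad \|\nabla_v\varphi_s\mathbf 1_L\|_p\lessapprox1,\qquad \nu\int_0^{t_*}\big\||\nabla_v\varphi_s|^2\mathbf 1_L\big\|_p\,ds\lessapprox\eta^{-1}. \tag{11}$$

For the third estimate, (6) is applied with $m=1+\int|\nabla_v\varphi_s|^2\mathbf 1_L$.

## 3. The stopped and tilted hierarchy

Let $\varphi$ be as in (10), or let $\varphi=0$ and $t_*=T$. Let $\theta(s)=\theta_0e^{-4s}$, with $\theta_0\in\{0,1/A\}$. For $0\le k\le N$ and $s\le t_*$, define

$$U_k=\frac1N\sum_{i<j\le k}\Psi(X_{ij}),\qquad Q^k_s=\theta(s)\Big(\frac12\sum_{i\le k}|Z_i(s)|^2+U_k(s)\Big)+4\int_0^s\theta U_k\,dr,$$

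$$Y_j(s)=\frac\lambda N\Big(\varphi_s(Z_j(s))-\int\varphi_0f_0-\int_0^s\nabla_v\varphi_r(Z_j(r))\cdot D(r,X_j(r))\,dr\Big),$$

$$M^k_s=\exp\Big(Q^k_s+\sum_{j>k}Y_j(s)\Big).$$

The first $k$ particles carry an energy weight, and the others carry the tilt.

For $s<\tau$, Lemma 4 gives $|Y_j|\lessapprox\lambda N^{-1}(\eta^{-2}+\varepsilon\eta^{-3})\le2N^{-2a}$. Hence $|Y_j|\le1$. Also $U_{k+1}-U_k\ge-\Pi$, so $Q^{k+1}-Q^k\ge-h-4$. Therefore

$$M^k_s\le e^{h+5}M^{k+1}_s\qquad(s<\tau). \tag{12}$$

**Proposition 5.** For all $0\le k\le N$, $t\le t_*$ and Borel $g\ge0$ on $\mathbb R^{6k}$,
$$\mathbb E\big[\mathbf 1_{t<\tau}\,M^k_t\,g(Z^{[k]}(t))\big]\le C^{k+1}\|g\|_p .$$
For $k=0$, $g$ is a constant and $\|g\|_p=g$.

*Proof.* Let $\alpha_k(t)$ be the supremum of the left side over $g\ge0$ with $\|g\|_p\le1$. By duality, it suffices to consider $g\in C_c^\infty$. Set $\alpha_{N+1}=\alpha_{N+2}=0$.

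For fixed $N$, the functions $\alpha_k$ are bounded. Indeed, the $N$-particle density is at most $(Ae^{3T})^N$, and before $\tau$ both the configuration and $M^k$ are bounded.

**Step 1: the dual equation.** Fix $t$ and $0\le g\in C_c^\infty$ with $\|g\|_p=1$. Let $\psi\ge0$ solve $(\partial_s+\mathcal L_k)\psi=0$ with $\psi_t=g$, where
$$\mathcal L_k=\sum_{i\le k}\Big[v_i\cdot\nabla_{x_i}+\Big(E_\eta(s,x_i)+\frac1N\sum_{j\le k}S(x_i-x_j)+(2\nu\theta-\beta)v_i\Big)\cdot\nabla_{v_i}+\nu\Delta_{v_i}\Big].$$
For $k=0$, take $\psi\equiv1$. For $k\ge1$, all space derivatives of the drift are bounded, so $\psi_s$ is smooth and rapidly decreasing.

The forces do not contribute to the divergence of the drift, which equals $3k(2\nu\theta-\beta)\ge-3k$. Hence
$$\frac d{ds}\int\psi^p\ge-3k\int\psi^p+\nu p(p-1)\int_{\psi>0}\psi^{p-2}|\nabla_v\psi|^2.$$
This is justified by using $(\psi+\kappa)^p-\kappa^p$ and letting $\kappa\downarrow0$. Here $|\nabla_v\psi|$ is the Euclidean norm in $\mathbb R^{3k}$.

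By Hölder's inequality, $\|\nabla_v\psi\|_p^2\le\|\psi\|_p^{2-p}\int_{\psi>0}\psi^{p-2}|\nabla_v\psi|^2$. Thus
$$\frac d{ds}\|\psi\|_p^2\ge-6k\|\psi\|_p^2+2\nu(p-1)\|\nabla_v\psi\|_p^2.$$
Since $p-1\ge1/L$, this yields

$$\|\psi_s\|_p\le e^{3k(t-s)},\qquad\int_0^te^{-6k(t-s)}\|\nabla_v\psi_s\|_p^2\,ds\le\frac L\nu. \tag{13}$$

**Step 2: Itô's formula.** For $i\le k$, put $G_i=N^{-1}\sum_{j>k}S_{ij}$. We have $\dot U_k=-N^{-1}\sum_{i,j\le k}V_i\cdot S_{ij}$ and $\theta'=-4\theta$. All terms involving $U_k$ or the internal forces therefore cancel in $dQ^k$:
$$dQ^k=\theta\sum_{i\le k}\Big(-2|Z_i|^2+X_i\cdot V_i+V_i\cdot(E_\eta+D+G_i-\beta V_i)+3\nu\Big)ds+\sqrt{2\nu}\,\theta\sum_{i\le k}V_i\cdot dB_i.$$
The equation for $\varphi$ gives
$$dY_j=\frac\lambda N\nabla_v\varphi_s(Z_j)\cdot\Big(\frac1N\sum_lS_{jl}\,ds+\sqrt{2\nu}\,dB_j\Big).$$

Exponentiating adds the drift
$$\nu\theta^2\sum_{i\le k}|V_i|^2+\frac{\nu\lambda^2}{N^2}\sum_{j>k}|\nabla_v\varphi_s(Z_j)|^2.$$
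Before $\tau$ we have
$$-2|Z_i|^2+X_i\cdot V_i+V_i\cdot(E_\eta+D)+\nu\theta|V_i|^2\le C,$$
as well as $\theta|V_i|\le L\le\lambda$ and $\|\nabla_v\varphi_s\|_\infty\le N$.

The cross variation of $M^k$ and $\psi_s(Z^{[k]})$ is $2\nu\theta M^k\sum_{i\le k}V_i\cdot\nabla_{v_i}\psi\,ds$. This term is included in $\mathcal L_k$. So before $\tau$, the drift of $M^k\psi_s(Z^{[k]})$ is at most $M^k(R_1+R_2+R_3+R_4)$, where

$$R_1=C_2k\,\psi+\varepsilon\sqrt k\,|\nabla_v\psi|,\qquad R_2=\frac1N\sum_{i\le k<j}|S_{ij}|\big(|\nabla_{v_i}\psi|+2\lambda\psi\big),$$

$$R_3=\frac{\lambda\psi}{N^2}\sum_{\substack{j,l>k\\ j\ne l}}|\nabla_v\varphi_s(Z_j)|\,|S_{jl}|,\qquad R_4=\frac{\nu\lambda^2\psi}{N^2}\sum_{j>k}|\nabla_v\varphi_s(Z_j)|^2.$$

All integrands are bounded up to $\tau$, and $M^k\psi\ge0$. Stopping at $t\wedge\tau$ gives

$$\mathbb E[\mathbf 1_{t<\tau}M_t^kg]\le\mathbb E[\mathbf 1_{\tau>0}M^k_0\psi_0]+\sum_{n=1}^4\int_0^tI_n(s)\,ds,\qquad I_n(s)=\mathbb E[\mathbf 1_{s<\tau}M^k_sR_n]. \tag{14}$$

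**Step 3: the initial term.** On $\{\tau>0\}$ we have $U_k(0)\le k$. The variables $Y_j(0)$ are independent, centred and bounded by $1$. By Lemma 4, their variance is $\lesssim\lambda^2/(N^2\eta)$. Hence

$$\mathbb E\exp\sum_{j>k}Y_j(0)\le\exp\big(C\lambda^2/(N\eta)\big)\le2. \tag{15}$$

The function $e^{\theta_0|z|^2/2}f_0$ is bounded in $L^1\cap L^\infty$. By independence and Hölder's inequality, the initial term in (14) is at most $C_3^{k+1}\|\psi_0\|_p$, for some $C_3\ge1$.

**Step 4: the other terms.** By the definition of $\alpha_k$,
$$I_1\le\big(C_2k\|\psi_s\|_p+\varepsilon\sqrt k\|\nabla_v\psi_s\|_p\big)\alpha_k(s).$$

Both $M^k$ and $\tau$ are symmetric in the labels larger than $k$. In $I_2,I_3,I_4$ we may therefore replace $j$ by $k+1$ and $l$ by $k+2$. We then apply (12) once or twice, and insert $\mathbf 1_L$ in the new variables.

Since $p\le2$, Minkowski's inequality gives $\sum_i\|\nabla_{v_i}\psi\|_p\le\sqrt k\|\nabla_v\psi\|_p$. With (11), we obtain
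$$I_2\lessapprox e^h\eta\big(\sqrt k\|\nabla_v\psi_s\|_p+\lambda k\|\psi_s\|_p\big)\alpha_{k+1}(s),$$
$$I_3\lessapprox e^{2h}\lambda\eta\,\|\psi_s\|_p\,\alpha_{k+2}(s),$$
$$I_4\lesssim e^h\frac{\nu\lambda^2}N\big\||\nabla_v\varphi_s|^2\mathbf 1_L\big\|_p\|\psi_s\|_p\,\alpha_{k+1}(s).$$

**Step 5: closing the hierarchy.** Let $C_0=4C_2+4$ and $\bar\alpha_k=\sup_{t\le t_*}e^{-C_0kt}\alpha_k(t)$. By (13) and the Cauchy–Schwarz inequality,
$$\int_0^te^{-C_0k(t-s)}k\|\psi_s\|_p\,ds\le\frac1{C_0-3},\qquad\int_0^te^{-C_0k(t-s)}\sqrt k\|\nabla_v\psi_s\|_p\,ds\le\sqrt{L/\nu}.$$
Multiply (14) by $e^{-C_0kt}$, use (11) for $I_4$, and take suprema. This gives
$$\bar\alpha_k\le C_3^{k+1}+\Big(\frac14+\varepsilon\sqrt{\frac L\nu}\Big)\bar\alpha_k+e^{C\sqrt L+2h}\Big(\frac\eta{\sqrt\nu}+\lambda\eta+\frac{\lambda^2}{N\eta}\Big)(\bar\alpha_{k+1}+\bar\alpha_{k+2}).$$
By (5), for large $N$ and every $k$,
$$\bar\alpha_k\le C_3^{k+1}+\tfrac12\bar\alpha_k+N^{-a/3}(\bar\alpha_{k+1}+\bar\alpha_{k+2}).$$
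The finite number $R=\max_kC_3^{-k-1}\bar\alpha_k$ thus satisfies $R\le1+R/2+2C_3^2N^{-a/3}R$. Hence $R\le4$. ∎

We use three special cases. With $\varphi=0$, $\theta_0=0$ and $k\ge1$,

$$\mathbb E[\mathbf 1_{t<\tau}\,g(Z^{[k]}(t))]\le C^k\|g\|_p. \tag{16}$$

Next take $\varphi=0$ and $\theta_0=1/A$, and put $c=\theta(T)/2$. Before $\tau$ we have $4\int_0^t\theta U_k\ge-4k$. Regarding $U_k$ as a function on $\mathbb R^{6k}$, we get for $k\ge1$

$$\mathbb E[\mathbf 1_{t<\tau}\,g(Z^{[k]}(t))]\le C^k\big\|g\,e^{-c\sum_i|z_i|^2-\theta(t)U_k}\big\|_p. \tag{17}$$

Finally, with $k=0$ and $t=t_*$,

$$\mathbb E\Big[\mathbf 1_{t_*<\tau}\exp\sum_{j=1}^NY_j(t_*)\Big]\le C. \tag{18}$$

**Lemma 6.** Let $g\ge0$ on $\mathbb R^6$ satisfy $\int\omega g\le m$ and $\|g\|_\infty\le Nm/L$. Then, for each $t\le T$,
$$\mathbb P\Big(t<\tau,\ \frac1N\sum_jg(Z_j(t))>Cm\Big)\le N^{-100}.$$

*Proof.* Let $k=\lceil L\rceil$ and $u_i=N^{-1}\sum_{j<i}\Psi_-(x_i-x_j)$ for $i\le k$. Then $-\theta U_k\le\sum_iu_i$. Before $\tau$ we have $u_i\le h$. Moreover, $u_i\le1$ unless $x_i$ is within $N^{-1/2}$ of some $x_j$ with $j<i$.

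Apply (17) to $\prod_ig(z_i)\mathbf 1_{u_i\le h}$. The function inside the norm is at most
$$\prod_{i\le k}g(z_i)e^{-c|z_i|^2}\Big(e+e^h\sum_{j<i}\mathbf 1_{|x_i-x_j|\le N^{-1/2}}\Big).$$
Integrate in $z_k,z_{k-1},\dots,z_1$. Each integration contributes at most $C(m+e^hkN^{-3/2}\|g\|_\infty)\lesssim m$. The supremum of the product is at most $(N^2m)^k$. By (6),
$$\mathbb E\Big[\mathbf 1_{t<\tau}\prod_{i\le k}g(Z_i)\Big]\le(C'm)^k\qquad\text{for some }C'\ge1.$$

Put $w_j=g(Z_j)/N\le m/L$. If $\sum_jw_j>u\ge4m$, then the sum of $w_{j_1}\cdots w_{j_k}$ over ordered tuples of distinct indices is at least $(u/2)^k$. By exchangeability and Markov's inequality, this event and $\{t<\tau\}$ occur together with probability at most $(2C'm/u)^k$. Take $u=2e^{100}C'm$. ∎

## 4. The stopping time is not reached

**Proposition 7.** $\mathbb P(\tau\le T)\le\pi_N$.

*Proof.* Let $\mathcal T=N^{-5}\mathbb Z\cap[0,T]$. Let $\mathcal Y$ be an $N^{-2}$-net of $\{|y|\le L\}$ with at most $N^7$ points. Before $\tau$, the field $D$ is Lipschitz in $(t,x)$ with constant $CL\eta^{-3}\le N$. Here we use $|V_j|\le L$ and $\mathbb E|\bar V_1|\lesssim1$.

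**Step 0: time zero.** The initial particles are independent with density $f_0$. Outside a negligible event, the following hold:

- $\max_i|Z_i(0)|<L$, by (4);
- every ball of radius $\eta$ contains $\lesssim N^{3a}$ particles, by Chernoff's bound on a net of balls;
- $\bar D(0)\lesssim L/\lambda$, so that $\bar D(0)<\varepsilon$, by (15) with $k=0$, $t_*=0$ and $y\in\mathcal Y$.

The probability that some pair is within distance $N^{-9/10}$ is $\lesssim N^{-7/10}$. If no pair is, then $N^{-1}\sum_{j\ne i}|\Psi(X_{ij})|\lesssim N^{3a-1/10}$ for every $i$. Thus $\mathbb P(\tau=0)\lesssim N^{-7/10}$.

From now on, suppose that $0<\tau\le T$.

**Step 1: condition (τ1).** Let $t$ be the last point of $\mathcal T$ strictly before $\tau$. The forces are $O(N^4)$. Outside a negligible event, all Brownian oscillations on the grid intervals are at most $1$.

Hence $|Z_i(\tau)|\ge L$ implies $|Z_i(t)|\ge L/2$. For given $i$ and $t$, this has probability $\lesssim e^{-cL^2/8}$, by (17) with $k=1$. The union over $i$ and $t$ is negligible.

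Next, $|X_{ij}(\tau)|\le N^{-3/2}$ implies $|X_{ij}(t)|\le2N^{-3/2}$. If $\iota=1$, then (8) gives $U_2\ge\sqrt N/4$ for this pair. By (17) with $k=2$, the union of these events is negligible.

If $\iota=-1$, then $\Pi\le h$ on $[0,\tau]$ by continuity. By (8),

$$|X_{ij}|\ge\frac1{3Nh}\quad\text{on }[0,\tau]\text{ for all }i\ne j. \tag{19}$$

So the distance condition cannot be met in this case.

**Step 2: condition (τ2).** Consider all $\varphi$ in (10) with $t_*\in\mathcal T$, $y\in\mathcal Y$, and $\pm\mathbf e$ a coordinate vector. There are $O(N^{12})$ of them. Outside a negligible event, the following two statements hold for each one with $t_*<\tau$.

First, $\sum_jY_j(t_*)\le100L$, by (18).

Second, $N^{-1}\sum_jg_s(Z_j(s))\le CL$ for all $s\le t_*$ outside a set of measure $N^{-10}$. To see this, apply Lemma 6 to $g_s$ with $m=CL$, as Lemma 4 permits. Then use Fubini's theorem and Markov's inequality.

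On the exceptional set of times, $|\nabla_v\varphi||D|\le N$. The definition of $Y_j$ therefore gives
$$\frac1N\sum_j\mathbf e\cdot K_\eta(y-X_j(t_*))-\int\varphi_0f_0\le\frac{100L}\lambda+N^{-9}+CL\int_0^{t_*}J(t_*-s)\bar D(s)\,ds.$$

The variables $\bar X_1$ and $\bar X_1^\eta$ have bounded densities. By (7) and (9),
$$\Big|\int\varphi_0f_0-\mathbf e\cdot E_\eta(t_*,y)\Big|\le\mathbb E\big|K_\eta(y-\bar X^\eta_1(t_*))-K_\eta(y-\bar X_1(t_*))\big|\lessapprox\eta\le\lambda^{-1}.$$

The Lipschitz bound on $D$ lets us pass from the nets to all points. We get
$$\bar D(t)\le\frac{e^{C\sqrt L}}\lambda+C\sqrt L\int_0^te^{C_1\sqrt L(t-s)}\bar D(s)\,ds\qquad(t<\tau).$$
Gronwall's lemma, applied to $e^{-C_1\sqrt Lt}\bar D(t)$, gives $\bar D(t)\lessapprox\lambda^{-1}=N^{-a}\varepsilon$. By continuity, $\bar D(\tau)<\varepsilon$.

This completes the proof for $\iota=1$. In the remaining steps, $\iota=-1$.

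**Step 3: close pairs are isolated.** Let $\ell=N^{-9/10}$ and $t_n=n\ell$. Outside an event of probability $\lessapprox N^{-1/10}$, the following hold for every $n$ with $t_n<\tau$:

- **(G1)** At time $t_n$, every ball of radius $3\eta$ contains $\lesssim N^{3a}$ particles.
- **(G2)** At time $t_n$, all distances exceed $1/N$.
- **(G3)** At time $t_n$, there are no distinct $i,j,l$ with $|X_{ij}|\le3L\ell$ and $|X_{il}|\le N^{-1/2}$.
- **(G4)** All Brownian oscillations on $[t_n,t_{n+1}]$ are at most $N^{-2/5}$.

Indeed, the failure of (G1) is negligible, by Lemma 6 on a net of balls with $m=C\eta^3$. The failure of (G4) is negligible by Gaussian tails. By (16) and (6), the failure probabilities of (G2) and (G3) are respectively
$$\lessapprox\ell^{-1}N^2N^{-3}=N^{-1/10}\qquad\text{and}\qquad\lessapprox\ell^{-1}N^3\ell^3N^{-3/2}=N^{-3/10}.$$

Assume (G1)–(G4). During $[t_n,t_{n+1}\wedge\tau]$, a particle moves by at most $L\ell$. So at all times up to $\tau$, each particle has $\lesssim N^{3a}$ others within distance $\eta$. Those at distance more than $\ell$ contribute $O(N^{3a-1/10})=o(1)$ to its sum in the definition of $\Pi$. Thus
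$$\Pi(t)\le o(1)+\frac1N\sum_{i<j}|\Psi(X_{ij})|\mathbf 1_{|X_{ij}|\le\ell}.$$
By (16), the expectation of the last term on $\{t<\tau\}$ is $\lessapprox N\ell^2=N^{-4/5}$. Hence $\int_0^\tau\Pi<1$, outside a further event of probability $\lessapprox N^{-4/5}$.

**Step 4: deep encounters are rare.** It remains to treat the case $\Pi(\tau)=h$. Let the maximum be attained at $i$, and let $t_n<\tau\le t_{n+1}$.

By Step 3, some $j$ has $|X_{ij}(\tau)|\le\ell$, and so $|X_{ij}(t_n)|\le3L\ell$. By (G3), all other particles stay at distance at least $N^{-1/2}/2$ from both $i$ and $j$ during $[t_n,\tau]$. Their contribution to $\Pi(\tau)$ is $o(1)$, so

$$|X_{ij}(\tau)|\le\frac2{Nh}. \tag{20}$$

Their short-range force on $i$ or $j$ is $O(N^{3a})$. The friction and the field $E_\eta+D$ are $O(L)$.

Write $x=X_{ij}$, $x_0=x(t_n)$ and $w_0=V_i(t_n)-V_j(t_n)$. Define $u$ by $\dot u=\frac2NS(x)$ and $u(t_n)=w_0$. By (G4) and the force bounds just obtained,
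$$\dot x=u+\xi,\qquad|\xi|\lesssim N^{-2/5},\qquad|u|\le3L\qquad\text{on }[t_n,\tau].$$
Since $S=-\nabla\Psi$ is a central force,
$$\frac d{dt}(x\times u)=\xi\times u,\qquad\frac d{dt}\Big(\frac{|u|^2}2+\frac2N\Psi(x)\Big)=-\frac2NS(x)\cdot\xi.$$

The angular momentum therefore changes by $O(LN^{-13/10})$. By (19), the energy changes by $O(\ell Nh^2N^{-2/5})=o(1)$. As $-1/|x|\le\Psi(x)\le0$, it follows that

$$|u|^2\le|w_0|^2+1+\frac4{N|x|}. \tag{21}$$

Evaluate the angular momentum at $\tau$, using (20) and (21). This gives $|x_0\times w_0|\lesssim\langle w_0\rangle/(N\sqrt h)$.

By (21), $|\dot x|\lesssim\langle w_0\rangle$ until $|x|$ first reaches $1/N$. With (G2), this shows that at time $t_n$ the pair lies in the set
$$\mathcal C=\Big\{\frac1N\le|x_0|\le C\ell\langle w_0\rangle,\quad|x_0\times w_0|\le\frac{C\langle w_0\rangle}{N\sqrt h}\Big\}.$$

For fixed $w_0\neq0$, the vector $x_0$ lies in a cylinder of volume
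$$\lesssim\frac{\ell\,\langle w_0\rangle^3}{N^2h\,|w_0|^2}.$$
The function $|w_0|^{-2}$ is locally integrable on $\mathbb R^3$, and $-U_2\le1$ on $\mathcal C$. By (17) with $k=2$ and (6),
$$\mathbb P\big(t_n<\tau,\ (Z_i,Z_j)(t_n)\in\mathcal C\big)\lesssim\frac\ell{N^2h}.$$
Summing over at most $N^2$ pairs and $O(1/\ell)$ times gives $O(1/h)=O(1/\log N)$. ∎

## 5. Proofs of the main results

### Proof of Theorem 1(a)

Take $\Omega_N=\{\tau>T\}$. On this event, all distances exceed $N^{-3/2}>r_0$ throughout $[0,T]$. So $\zeta>T$, and $Z$ solves the system (1) with the exact force.

By Lemma 3(2) and (9), on $\Omega_N$ we have
$$\sup_{t\le T}|Z_i-\bar Z_i|\lessapprox\eta+\varepsilon+\int_0^T\frac1N\sum_j|S_{ij}|\,dt.$$
By (16) and (6), $\mathbb E[\mathbf 1_{t<\tau}|S_{12}|]\lessapprox\eta$. The expectation in (a) is therefore $\lessapprox\varepsilon$. This is at most $N^{-1/3+4a}=N^{-1/3+\delta/3}$. ∎

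### Proof of Theorem 1(b)

In this proof, constants may depend on $k$. Let $g$ be smooth, with $0\le g\le1$ and support in $\{\max_i|z_i|\le L+1\}$. Then $\|g\|_p\lesssim L^{6k}$. Let $\psi$ solve the dual equation of Section 3 with $\theta_0=0$ and $\psi_t=g$. Then $0\le\psi\le1$, and by (13),
$$\int_0^t\|\nabla_v\psi_s\|_p\,ds\lessapprox\nu^{-1/2}.$$

The drift of $\psi_s(Z^{[k]})$ is $\sum_{i\le k}(D(s,X_i)+G_i)\cdot\nabla_{v_i}\psi$. Stopping at $\tau$ and using (16) and (11) gives

$$\mathbb E[\mathbf 1_{t<\tau}\,g(Z^{[k]}(t))]\le\int\psi_0f_0^{\otimes k}+e^{C\sqrt L}\varepsilon\nu^{-1/2}. \tag{22}$$

Now let $\sigma$ be the first time at which two of $\bar X_1,\dots,\bar X_k$ are within distance $\eta$. Outside a negligible event, their speeds are at most $L$ on $[0,T]$. Checking the distances at multiples of $\eta$ and using (4) gives
$$\mathbb P(\sigma\le T)\lesssim\eta^{-1}(L\eta)^3.$$

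Before $\sigma$, the drift of $\psi_s(\bar Z^{[k]})$ is $\sum_i(E-E_\eta)(s,\bar X_i)\cdot\nabla_{v_i}\psi$. Since $f_s\lesssim\omega$ and $\psi\le1$, stopping at $\sigma$ gives

$$\int\psi_0f_0^{\otimes k}\le\int gf_t^{\otimes k}+\mathbb P(\sigma\le T)+e^{C\sqrt L}\eta\nu^{-1/2}. \tag{23}$$

Combine (22) and (23), and approximate indicators. Recall that $\max_i|Z_i|<L$ before $\tau$. For every Borel set $\Gamma$, we obtain
$$\mathbb P\big(t<\tau,\ Z^{[k]}(t)\in\Gamma\big)\le f_t^{\otimes k}(\Gamma)+C_k\nu^{-1/2}N^{-1/3+4a}.$$
Apply this to $\Gamma$ and to its complement, and use Proposition 7. ∎

### Proof of Corollary 2

We use two classical existence theorems, both valid for either sign.

- **Pfaffelmoser [15].** For $0\le f_0\in C_c^1(\mathbb R^6)$, the Vlasov–Poisson equation has a global classical solution. Its support is bounded on bounded time intervals.
- **Bouchut [2].** Let $\nu>0$ and $\beta\ge0$. Let $0\le f_0\in L^1\cap L^\infty$ have a finite velocity moment of some order greater than $6$. Then (2) has a global solution with $E\in L^\infty([0,T]\times\mathbb R^3)$ for every $T$.

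*Part 2.* Bouchut's solution is the $L^1$ limit of the solutions of the linear equation with $E$ mollified. This follows from Duhamel's formula, because the velocity gradient of the Kolmogorov kernel has $L^1$ norm $O(t^{-1/2})$.

Lemma 3(1) then gives $f_t\le C\omega$, where $C$ depends only on $f_0$, $T$ and $\int_0^t\|E\|_\infty$. Hence $\rho$ is bounded and $E$ is log-Lipschitz. The approximating flows converge, so $f_t$ is the law of (3). Thus (4) holds for some $A$.

*Part 1.* Let $f$ be Bouchut's solution with parameters $\nu,\beta$. Let $E^0$ and $\bar Z^0$ be the field and characteristics of $f^0$, with $\bar Z^0(0)=\bar Z(0)$. Let $t_1\le T$ be the largest time such that
$$\int_0^{t_1}\|E\|_\infty\,dt\le1+\int_0^T\|E^0\|_\infty\,dt.$$
On $[0,t_1]$ we have $f_t,f_t^0\lesssim\omega$, uniformly in $\nu$ and $\beta$.

We compare the characteristics in the spirit of [12, 13]. Write the fields as expectations over an independent copy of $(\bar Z,\bar Z^0)$. Split $K=K_r+(K-K_r)$ and use (7). For $r\le1/2$ this gives
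$$\mathbb E|E(\bar X)-E^0(\bar X^0)|\lesssim r+\log(1/r)\,\mathbb E|\bar X-\bar X^0|.$$
Take $r=\sqrt\nu+\beta$. The Gronwall argument of Lemma 3(2), in integral form, yields
$$m:=\sup_{t\le t_1}\mathbb E|\bar Z-\bar Z^0|\lesssim re^{C\sqrt{\log(1/r)}}\longrightarrow0\qquad(\nu,\beta\to0).$$

The same splitting gives $\|E-E^0\|_\infty\lesssim\inf_{r'>0}(r'+m/r'^3)\to0$, uniformly on $[0,t_1]$. Hence $t_1=T$ for small $\nu$ and $\beta$. So (4) holds with a constant $A$ independent of $N$, and Theorem 1(b) applies.

It remains to show that $f_t\to f_t^0$ in $L^1$. The convergence holds weakly, since $m\to0$. The Jacobian formula gives
$$\|f_t\|_2\le e^{3\beta t/2}\|f_0\|_2=e^{3\beta t/2}\|f_t^0\|_2,$$
so the convergence is strong in $L^2$. The common bound by $C\omega$ upgrades it to $L^1$. ∎
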